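\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Anderson localization in a perforated domain with random Fourier boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an elliptic operator in a periodically perforated space, with independent random coefficients in the Fourier conditions on the holes. Their common law is only required to be bounded and non-degenerate, so Bernoulli coefficients are allowed. In every dimension $d\ge2$ we prove that the lower part of the spectrum is almost surely pure point, with exponentially decaying eigenfunctions and dynamical localization. For a small period this holds, to leading order, up to the homogenized threshold. Localization is also proved for Dirichlet holes placed at random sites of a lattice. The proof uses neither a Wegner estimate nor a Landis type lower bound for solutions.
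\end{abstract}

\section{Introduction}

This paper concerns a divergence form elliptic operator in a periodically perforated space $\Omega_\ve\subset\R^d$, $d\ge2$, in which each hole carries its own Fourier (Robin) condition. The eigenvalue problem is
\begin{equation}\label{prob}
\left\{
\begin{array}{ll}
-{\rm div}(a(x/\ve)\nabla u(x))=\lambda u(x), & x\in\Omega_\ve,\\[2mm]
a(x/\ve)\nabla u(x)\cdot n=-q_z\,u(x), & x\in\Sigma^z_\ve,\quad z\in\Z^d,
\end{array}
\right.
\end{equation}
where $\ve$ is the period and $\Sigma_\ve^z$ is the boundary of the hole with index $z$. The assumptions that matter are the following.
\begin{itemize}
\item The coefficients $q_z\ge0$ are independent, identically distributed and bounded.
\item Their law is not concentrated at one point. It need not have a density, and it may consist of two atoms.
\item The periodic matrix $a$ is Lipschitz continuous.
\end{itemize}

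Chiad\`o Piat, Pankratova and Piatnitski \cite{CPP} considered \eqref{prob} in a bounded domain, with a smooth function $q(x)$ in place of $q_z$. They showed that the holes act as a large potential proportional to $q(x)/\ve$, and that a non-degenerate minimum of $q$ traps the first eigenfunctions at the scale $\ve^{1/4}$. A similar effect for locally periodic potentials was found in \cite{AP}. In both works the trap is supplied by a slow variable.

We ask whether localization persists in a medium that is statistically homogeneous. Averaging then gives a constant potential $\bar\varkappa/\ve$, which traps nothing. We prove that, for every $\varkappa<\bar\varkappa$ and small $\ve$, all the spectrum below $\varkappa/\ve$ is nevertheless pure point with exponentially decaying eigenfunctions. The same is true near the bottom of the spectrum for every $\ve>0$. It is also true at low energy for the Dirichlet problem in which each hole is present with a fixed probability, that is, for Bernoulli hard obstacles.

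For laws with a bounded density, localization is usually proved by multiscale analysis \cite{FS,DK,St}. Its main input is a Wegner estimate, which bounds the probability that a box has an eigenvalue close to a given energy. Random Fourier conditions on the boundary of a waveguide are studied in \cite{WG}. Bernoulli disorder is much harder. It was treated in dimension one in \cite{CKM}, and for $-\Delta+V$ in $\R^d$ by Bourgain and Kenig \cite{BK}; see \cite{GHK,GK} for Poisson potentials and general laws, and \cite{DS,LZ} for the lattices $\Z^2$ and $\Z^3$.

The Wegner estimate of \cite{BK} rests on a Landis type bound: a bounded solution cannot decay faster than $\exp(-Cr^{4/3}\log r)$. That argument tolerates exponents only slightly larger than $4/3$. In the presence of holes, or of a variable matrix $a$, the known general bound is $\exp(-e^{Cr})$. For Lipschitz coefficients this rate does occur \cite{KLP}, and the large-scale estimates for periodic coefficients \cite{AKS} do not cover such rapid decay. To our knowledge, localization for Bernoulli disorder has therefore been open both in periodically perforated domains and for general periodic Lipschitz coefficients.

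Our method does not estimate the distance from the energy to the spectrum. We enclose each defect of the medium in an \emph{inert} set. Seen from outside, such a set behaves like a region where the energy lies below the spectrum, however close its own eigenvalues may be. The failure of inertness is measured by the negative index of a quadratic form, and this index cannot increase when the set grows. Changing one well chosen hole lowers it. Only ratios of amplitudes enter this argument, and the local three-ball inequality suffices to control them.

Several ingredients have precedents. Free sites come from \cite{BK}, and Bernoulli decompositions from \cite{AGKW}. Removing resonances one at a time in growing collars is an idea of Imbrie \cite{Im} for lattice models, and a martingale argument on successive shells is used for a hierarchical lattice model in \cite{LSZ}. Those works rely on an exponential lower bound special to the lattice. Our hierarchy of islands is of the kind used in \cite{FS,DRS}, and the final estimate for products of eigenfunction norms has the form used in \cite{GK}.

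\section{Problem statement}

Let $G$ be a non-empty open set with smooth boundary $\Sigma^0$ and $\overline G\subset(0,1)^d$. We assume that $Y=(0,1)^d\setminus\overline G$ is connected. Put
$$
\Omega=\R^d\setminus\bigcup_{z\in\Z^d}(z+\overline G),\qquad \Sigma^z=z+\Sigma^0,\qquad \Omega_\ve=\ve\Omega,\qquad \Sigma_\ve^z=\ve\Sigma^z .
$$
The following conditions are imposed.
\begin{itemize}
\item[\textbf{(H1)}] The matrix $a$ is real, symmetric and uniformly elliptic.
\item[\textbf{(H2)}] It is $\Z^d$-periodic and Lipschitz continuous on $\R^d$.
\item[\textbf{(H3)}] The $q_z$ are independent, identically distributed, non-negative and bounded.
\item[\textbf{(H4)}] They are not almost surely constant.
\end{itemize}
Problem \eqref{prob} is the eigenvalue problem for the self-adjoint operator $H_\ve$ in $L^2(\Omega_\ve)$ given by the form
$$
\int_{\Omega_\ve}a(x/\ve)\nabla u\cdot\nabla u\,dx+\sum_zq_z\int_{\Sigma_\ve^z}u^2\,d\sigma,\qquad u\in H^1(\Omega_\ve).
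$$
Let $q_-$ be the minimum of the support of $q_0$, and set
$$
\varkappa_-=\frac{|\Sigma^0|_{d-1}}{|Y|_d}\,q_-,\qquad
\bar\varkappa=\frac{|\Sigma^0|_{d-1}}{|Y|_d}\,\mathbb Eq_0>\varkappa_- .
$$
Denote by $\lambda_-^\ve$ the lowest periodic eigenvalue of \eqref{prob} with $q_z\equiv q_-$.

\begin{lemma}
Almost surely, $\inf{\rm spec}\,H_\ve=\lambda_-^\ve\le\varkappa_-/\ve$.
\end{lemma}
\begin{proof}
Monotonicity in $q_z$ gives $H_\ve\ge\lambda^\ve_-$. For each $\delta>0$ there are arbitrarily large cubes in which all $q_z\le q_-+\delta$. Cutting off the periodic ground state in these cubes gives the equality. The last inequality follows by testing with a constant.
\end{proof}

\begin{definition}
A random operator $H$ is \emph{localized} in an interval $I$ if there is $m>0$ such that, almost surely, the spectrum in $I$ is pure point, every eigenfunction $u$ with eigenvalue in $I$ satisfies $e^{m|x|}u\in L^2$, and
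$$
\sup_{t\in\R}\big\|e^{m|x|}e^{-itH}\mathbf 1_I(H)\psi\big\|_{L^2}<\infty
$$
for every compactly supported $\psi\in L^2$.
\end{definition}

\begin{theorem}\label{Th-F}
Let $d\ge2$ and assume \textbf{(H1)--(H4)}.
\begin{enumerate}
\item For every $\ve>0$ there is $\delta>0$ such that $H_\ve$ is localized in $[\lambda_-^\ve,\lambda_-^\ve+\delta]$.
\item For every $\varkappa\in(\varkappa_-,\bar\varkappa)$ there is $\ve_0>0$ such that, for $\ve<\ve_0$, the operator $H_\ve$ is localized in $[0,\varkappa/\ve]$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Th-D}
Let $d\ge2$ and assume \textbf{(H1)--(H2)}. Remove each hole $z+\overline G$ from $\R^d$ independently with probability $p_0\in(0,1)$. The Dirichlet operator $-{\rm div}(a\nabla)$ in the remaining domain is localized in $[0,\delta]$ for some $\delta>0$.
\end{theorem}

In Theorem \ref{Th-D} the spectrum starts at $0$, because there are arbitrarily large cubes without holes.

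\begin{remark}
In both theorems the randomness of a cell is monotone: one of its states has a larger quadratic form than another. We do not treat random shapes with a fixed finite Fourier coefficient, where this fails. Nothing is claimed above the threshold $\bar\varkappa/\ve$.
\end{remark}

\section{Proof of Theorems \ref{Th-F} and \ref{Th-D}}

\subsection{Change of unknowns. Good blocks}

We work with period one. A \emph{cell} is a cube $z+[0,1)^d$. For a union $U$ of cells and an energy $E$, consider
\begin{equation}\label{form}
Q_U(u,v)=\int_{U\cap\Omega}(a\nabla u\cdot\nabla v-Euv)\,\vartheta\,dx+\sum_{z\in U}q_z\int_{\Sigma^z}uv\,\vartheta\,d\sigma ,
\end{equation}
where $\vartheta$ is a positive periodic Lipschitz function. The form domain $V(U)$ is $H^1$ of the interior of $U\cap\Omega$. We call this case (F). In case (D), corresponding to Theorem \ref{Th-D}, we take $\vartheta=1$, drop the surface term, integrate over $U$, and let $V(U)$ consist of the $H^1$ functions that vanish on the holes which are present.

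Let $H\ge0$ be the operator associated with $U=\R^d$ and $E=0$. Functions are real. We write $Q_U(u)=Q_U(u,u)$, and use the notation
$$
(u,v)_U=\int uv\,\vartheta\,dx,\qquad \|u\|_U^2=(u,u)_U,\qquad [u]_U^2=\|u\|_U^2+\|\nabla u\|_U^2 .
$$
Constants $c,C$ depend only on $d$, $a$, $\vartheta$, $G$ and an upper bound for $q_z$. Fix such a constant $E_0\in(0,1)$, small enough for Lemma \ref{lem-three}, and such that for $E\le E_0$ the form of a cell is positive on non-zero functions of mean zero.

A \emph{block} is a cube $Lb+[0,L)^d$, where $L$ is a large integer. We identify it with $b\in\Z^d$. Distances between blocks are measured in the maximum norm, and $B(x,r)$ is the set of blocks within distance $r$ of $x$. Blocks at distance one are adjacent. Paths and connected sets refer to this adjacency, and likewise for cells. The \emph{outer layer} $\Gamma U$ of a set of blocks $U$ consists of the blocks outside $U$ that are adjacent to it. We put
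$$
\gamma=L^{-5}.
$$

By \textbf{(H4)} there are $\beta>0$ and $q'<q''$ with $\PP(q_z\le q')\ge\beta$ and $\PP(q_z\ge q'')\ge\beta$. The medium can therefore be sampled as follows. Each cell is declared \emph{switchable} with probability $2\beta$. A switchable cell receives two random values $q^-\le q'$ and $q^+\ge q''$, and a fair coin selects one of them. The other cells are sampled from the remaining part of the law. In case (D) we take $\beta=\min(p_0,1-p_0)$, and the coin decides whether the hole is absent (state $-$) or present (state $+$).

The \emph{switch} of a block is its first switchable cell in lexicographic order. The \emph{coin of the block} is the coin of its switch. Given $E_1>0$, a block $b$ is \emph{good} if it has a switch and, for both values of its coin,
\begin{equation}\label{good}
Q_b(u)\ge\gamma[u]_b^2\qquad\text{for all }u\in V(b),\ E\le E_1 .
\end{equation}
Other blocks are \emph{bad}. Conditionally on all the other data, the coins of the blocks are independent and fair. Events defined below by the existence of a function with a Borel property are analytic sets, and hence are measurable for the completed probability.

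\begin{theorem}\label{Th-main}
There is $L_*$, depending only on the same data as $C$, with the following property. Suppose that $L\ge L_*$, $\gamma<E_1\le E_0/2$,
$$
\PP(\text{a given block is bad})\le\exp(-L^{3/2}),
$$
and, in case (F), $q''-q'\ge\gamma$. Then $H$ is localized in $[0,E_1-\gamma]$.
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{Th-F} and \ref{Th-D}]
The dilation $x\mapsto x/\ve$ turns \eqref{prob} into \eqref{form}, with $\vartheta=1$, coefficients $\ve q_z$ and $E=\ve^2\lambda$. Extension into the holes and the Poincar\'e and trace inequalities give, for the mean $\bar u$ of $u$ on a block,
\begin{equation}\label{poinc}
\|u-\bar u\|_b^2+\sum_{z\in b}\|u-\bar u\|^2_{L^2(\Sigma^z)}\le CL^2\|\nabla u\|_b^2 .
\end{equation}

For part 2 of Theorem \ref{Th-F}, choose $\varkappa'\in(\varkappa,\bar\varkappa)$, $E_1=\ve\varkappa'$ and $L=\lfloor\ve^{-1/4}\rfloor$. Fix a small $\delta>0$. By Hoeffding's inequality, outside an event of probability $Ce^{-c_\delta L^d}$, the block has a switch and the average of its $q_z$ exceeds $\mathbb Eq_0-\delta$ for both values of the coin. Then \eqref{poinc} yields, for $E\le E_1$,
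$$
Q_b(u)\ge(c-C_\delta\ve L^2)\|\nabla u\|_b^2+\ve L^d\bar u^2\big((1-\delta)(\mathbb Eq_0-\delta)|\Sigma^0|_{d-1}-\varkappa'|Y|_d\big).
$$
The last bracket is positive for small $\delta$, and $\ve L^2\to0$. So $Q_b(u)$ is at least a fixed multiple of $\ve[u]_b^2$. Since $\gamma=o(\ve)$ and $d\ge2$, Theorem \ref{Th-main} applies for small $\ve$.

For part 1, let $\varphi$ be the periodic ground state of the dilated problem with $q_z\equiv q_-$. It is positive and $C^1$ on $\overline\Omega$, by elliptic regularity and Hopf's lemma. The substitution $u=\varphi v$ gives \eqref{form} with $\vartheta=\varphi^2$, coefficients $\ve(q_z-q_-)$ and $E=\ve^2(\lambda-\lambda_-^\ve)$. In this problem, and in case (D), the following holds outside an event of probability exponentially small in $L^d$: the block has a switch, and for both values of its coin at least $\beta L^d/2$ of its cells have coefficient at least $q''>0$, or contain a Dirichlet hole. By \eqref{poinc}, the form at $E=0$ is then at least $2c_1L^{-2}[u]_b^2$, with $c_1>0$ independent of $L$. Take $E_1=c_1L^{-2}$ and $L$ large.
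\end{proof}

The rest of this section proves Theorem \ref{Th-main}. We always take $L$ sufficiently large.

\subsection{Inert sets}

For a finite set $U$ of blocks, let $\cW(U)$ be the space of $u\in V(U)$ for which there is $h=h(u)\in L^2$ such that
$$
Q_U(u,v)=(h,v)_U\qquad\text{for all $v\in V(U)$ vanishing near }\partial U .
$$
Thus $h=(H-E)u$, and no condition is imposed on $\partial U$. If $h=0$ we call $u$ a solution.

Let $\chi_U$ be a cut-off with bounded gradient which equals $1$ on $U$ and is supported in a neighbourhood of $U$ so thin that it meets no hole of $\Gamma U$. Testing with $\chi_Uv$ gives, for $u\in\cW(U\cup\Gamma U)$,
\begin{equation}\label{flux}
\big|Q_U(u,v)-(h,\chi_Uv)\big|\le C\sum_{b\in\Gamma U}[u]_b[v]_b .
\end{equation}
Here $v$ may belong to the form domain of a medium that differs from the given one outside $U$.

\begin{definition}
Let $K\ge1$. The set $U$ is \emph{$K$-inert} at the energy $E$ if
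$$
Q_U(u)+K\|u\|_U\|h(u)\|_U\ge0\qquad\text{for all }u\in\cW(U).
$$
\end{definition}

Suppose that $E\le E_1$ and that $U$ is a disjoint union of $K$-inert sets and of a set $O$ of good blocks. By the Cauchy--Schwarz inequality,
\begin{equation}\label{union}
Q_U(u)+K\|u\|_U\|h(u)\|_U\ge\gamma[u]_O^2 .
\end{equation}
In particular $U$ is $K$-inert.

Let $\sigma(U)$ be the set of eigenvalues in $U$ with either the Dirichlet or the Neumann condition on $\partial U$. By the choice of $E_0$, the number of its points in $[0,E_0]$ is at most twice the number of cells of $U$. Let $N^D(E)$ and $N^N(E)$ count the Dirichlet and Neumann eigenvalues below $E$. For $E\notin\sigma(U)$, the space $V(U)$ is the $Q_U$-orthogonal sum of the Dirichlet form domain and the space of solutions. Hence
\begin{equation}\label{index}
N^N(E)-N^D(E)=\text{negative index of $Q_U$ on the solutions}.
\end{equation}

\begin{lemma}\label{lem-energy}
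\begin{enumerate}
\item For each $U$ and $K$ there is a set $\mathcal U(U,K)$ of energies, determined by the medium in $U$, with the following properties. It is a union of at most $C(L^d\#U)$ intervals. For $E\in[0,E_1]$, if $U$ is $K$-inert then $E\notin\mathcal U(U,K)$, and if $E\notin\mathcal U(U,K)$ then $U$ is $4K$-inert.
\item Let $U$ be $K$-inert at $E$, let $u\ne0$ be a solution, and let $\tau>2Q_U(u)/\|u\|_U^2$. Then $\sigma(U)$ meets $[E-\tau,E+\tau]$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts, $X$ denotes the span of the Dirichlet eigenfunctions with eigenvalue below $E$.

1. The energies at which $U$ is not $K$-inert form an open set. Let $\mathcal U(U,K)$ be the union of those of its components that contain an energy $E\in[0,E_1]$ at which $U$ is not $4K$-inert. It remains to count them.

At such an $E$ there is $u$ with $\|u\|=1$ and $F:=-Q_U(u)>4K\|h\|$. Note that $F\le E_1$. Put $\tau=F/(4K)$. The same $u$ shows that $[E-\tau,E+\tau]$ lies in the component of $E$. Suppose this interval does not meet $\sigma(U)$. Then for $y\in X$,
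$$
Q_U(y+u)\le-\tau\|y\|^2+2\|h\|\|y\|-F<0 .
$$
So $N^N>N^D$ at $E$, and therefore in the whole gap of $\sigma(U)$ containing $E$. By \eqref{index}, this gap lies in the component. In either case the closure of the component contains a point of $\sigma(U)\cap[0,E_0]$. Each point belongs to at most two such closures.

2. Suppose the contrary. By \eqref{index}, $N^N(E+\tau)=N^N(E)=\dim X$. For $y\in X$ we have $Q_U(y,u)=0$, and so
$$
Q_U(y+u)-\tau\|y+u\|^2\le Q_U(u)-\tau\big(\|y\|^2+\|y+u\|^2\big)\le Q_U(u)-\tfrac\tau2\|u\|^2<0 .
$$
This gives $N^N(E+\tau)>\dim X$, a contradiction.
\end{proof}

\subsection{Enclosing a defect in an inert set}

Fix $E\in[0,E_1]$. Let
$$
D\ge D_0:=\exp(L^{5/4}),\qquad \ell=D^{1/100},\qquad R=D^{5/4}.
$$
Lengths and numbers of steps are rounded down to integers when necessary. For any fixed $C$, the numbers $e^{CL}$, $\gamma^{-C}$ and $(\log D)^C$ are smaller than $\ell^{1/10}$.

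Let $\cD$ be a disjoint union of finite connected $D$-inert sets, called \emph{cores}. The connected components of $\cD\cup\Gamma\cD$ are called \emph{clusters}. For a block $x$, let $\Lambda(\rho)$ be the union of $B(x,\rho)$ and all clusters meeting $B(x,\rho+1)$. The layer $\Gamma\Lambda(\rho)$ meets no cluster. Thus neither its blocks nor their neighbours belong to $\cD$.

\begin{proposition}\label{prop}
Suppose that
\begin{itemize}
\item the clusters meeting $B(x,R+1)$ have diameter at most $D$, and all but $\ell$ of them have diameter at most $\ell$;
\item the bad blocks of $B(x,2R)\setminus\cD$ lie in $B(x,D)$ and contain at most $\ell$ cells in total.
\end{itemize}
Freeze all data except the coins of the blocks in $B(x,2R)\setminus(\cD\cup B(x,2D))$, and let these be independent and fair. Then $\Lambda(R)$ is $\frac14D^{3/2}$-inert with probability at least $1-e^{-\sqrt D}$.
\end{proposition}

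The proof occupies this subsection. We first choose a sequence of shells. Let $\rho_0<\rho_1<\dots$ be the multiples $\rho$ of $2\ell$ in $[2D,R]$ such that no cluster of diameter greater than $\ell$ has a block at distance $\rho+1$ from $x$. Put $\Lambda_i=\Lambda(\rho_i)$ and $\Gamma_i=\Gamma\Lambda_i$. Then
$$
B(x,\rho_i)\subset\Lambda_i\subset B(x,\rho_i+\ell+1).
$$
The set $\Lambda_{i+1}\setminus\Lambda_i$ is a disjoint union of cores and good blocks, and it contains $\Gamma_i$. The neighbours of $\Gamma_i$ lie in $\Lambda_{i+1}\setminus(\Lambda_{i-1}\cup\cD)$. The excluded radii have total length at most $C\ell D$. So, with $g_i=\rho_{i+1}-\rho_{i-1}$,
\begin{equation}\label{radii}
\rho_i\le2\ell i+C\ell D,\qquad \sum_{i\in I}g_i\le4\ell\,\#I+C\ell D\quad\text{for any set $I$ of indices}.
\end{equation}

For $\eta\in(0,1]$ define quadratic forms by
$$
\pi_U(u)^2=\eta\|u\|_U^2+\eta^{-1}\|h(u)\|_U^2,\qquad
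S_i(u)=Q_{\Lambda_i}(u)+(D+i)\,\pi_i(u)^2,\qquad \pi_i=\pi_{\Lambda_i}.
$$
Let $n_i=n_i(\eta)$ be the negative index of $S_i$ on $\cW(\Lambda_i)$, and write $F_i=-S_i(u)$. For $u\in\cW(\Lambda_{i+1})$, inequalities \eqref{union} and \eqref{flux} give
\begin{align}
F_i-F_{i+1}&\ge\gamma[u]^2_{\Lambda_{i+1}\setminus(\Lambda_i\cup\cD)}+\pi_{i+1}(u)^2,\label{mono}\\
F_i&\le C[u]_{\Gamma_i}^2+\pi_{i+1}(u)^2.\label{upper}
\end{align}
By \eqref{mono}, restriction maps a negative subspace of $S_{i+1}$ injectively to a negative subspace of $S_i$. Also $S_0(u)\ge0$ if $u$ has mean zero on each cell of each bad block outside $\cD$. Hence
\begin{equation}\label{fuel}
\ell\ge n_0\ge n_1\ge n_2\ge\cdots .
\end{equation}
We shall show that this sequence reaches zero.

Let $u\in\cW(\Lambda_T)$ satisfy $F_T>0$. Then \eqref{mono} and \eqref{upper} imply, for $1\le i\le T$,
\begin{equation}\label{nu}
\nu_i:=\log\frac{F_{i-1}}{F_i}\ge c\gamma,\qquad \|h\|_{\Lambda_i}^2\le\pi_i(u)^2\le F_{i-1}.
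\end{equation}
Put $W=2\ell+1$. An index $i\in[1,T-W]$ is \emph{active} for $u$ if
$$
\nu_{i+1}+\dots+\nu_{i+2\ell}\ge\ell\nu_i,\qquad\text{that is,}\qquad F_{i+2\ell}\le e^{-\ell\nu_i}F_i .
$$
So $i$ is active unless the decay of $u$ slows down markedly after $\Gamma_i$.

\begin{lemma}\label{lem-active}
Let $u\in\cW(\Lambda_T)$ and $F_T>0$. Then
\begin{equation}\label{dexp}
F_i\ge\exp(-e^{CL\rho_i})\,\|u\|_{\Lambda_i}^2,\qquad i<T .
\end{equation}
If $T\ge\ell^3D$, at least $T/\ell^3$ indices are active.
\end{lemma}
\begin{proof}
Take the cell of $\Lambda_i$ on which $[u]$ is largest. If this value is at most $(F_i/\gamma)^{1/2}$, then \eqref{dexp} is clear. Otherwise use it as $M$ in the chain inequality \eqref{chain}, along a straight path from this cell to $\Gamma_i$. The path has length at most $CL\rho_i$. Both $[u]_{\Gamma_i}^2$ and $\|h\|^2_{\Lambda_{i+1}}$ are at most $F_i/\gamma$, and \eqref{dexp} follows. Since $F_0\le\|u\|^2_{\Lambda_0}$, we get in particular $\log\nu_1\le CL\rho_1$.

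Next we show that
\begin{equation}\label{accel}
\log\nu_{i+1}\le\log\nu_i+CLg_i,\qquad 1\le i\le T-2 .
\end{equation}
On the cells of $(\Lambda_{i+1}\cup\Gamma_{i+1})\setminus\Lambda_{i-1}$ outside $\cD$ we have $[u]^2\le F_{i-1}/\gamma$. Among the remaining cells of this set, take one where $[u]$ is largest. Move from it straight away from $x$, until the first cell outside $\cD$. This takes at most $CLg_i$ steps. The neighbours of the cells of $\cD$ on this path lie in one cluster, which is contained in $\Lambda_{i+1}\setminus\Lambda_{i-1}$. As above, \eqref{chain} shows that on every cell of $(\Lambda_{i+1}\cup\Gamma_{i+1})\setminus\Lambda_{i-1}$
$$
[u]^2\le M^2:=\exp(e^{CLg_i})F_{i-1}.
$$
If $F_{i+1}\ge F_i/2$, then \eqref{accel} follows from $\nu_i\ge c\gamma$. Otherwise $\pi_{i+1}(u)^2\le\pi_{i+2}(u)^2\le F_i/2$, and by \eqref{upper} some cell of $\Gamma_i$ has $[u]^2\ge D^{-C}F_i$. Apply \eqref{chain}, with the bound $M$, along the straight outward path from this cell to $\Gamma_{i+1}$. The result is
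$$
\nu_{i+1}\le e^{CLg_i}\big(\nu_i+e^{CLg_i}+C\log D\big).
$$
As $\nu_i\ge c\gamma$ and $g_i\ge\ell$, this gives \eqref{accel}.

If $i$ is not active, some $i'\in(i,i+2\ell]$ has $\nu_{i'}\le\nu_i/2$. Start at $i=1$. Move to $i+1$ from an active index and to $i'$ from an inactive one, and stop on passing $T-W$. Suppose this uses $k$ active and $k'$ inactive indices. By \eqref{radii}, \eqref{nu} and \eqref{accel}, $k'\le CL\ell(k+D)$. Therefore
$$
T-W\le k+2\ell k'\le CL\ell^2(k+D),
$$
and $k\ge T/\ell^3$.
\end{proof}

We say that there is a \emph{drop} at $i$ if $n_{i+W}<n_i$. Let $\omega^b$ be the configuration obtained from $\omega$ by flipping the coin of the block $b$. The size of the Cauchy data on $\Sigma^z$, taken from outside the hole, is denoted by
$$
\mathfrak c_z(u)=\|u\|_{L^2(\Sigma^z)}+\|a\nabla u\cdot n\|_{H^{-1/2}(\Sigma^z)} .
$$

\begin{lemma}\label{lem-flip}
Let $b\in\Gamma_i$ have switch $z$. In the configuration $\omega$, let $u\in\cW(\Lambda_{i+W})$ satisfy $F_{i+W}>0$. If $\omega^b$ has no drop at $i$, then $\mathfrak c_z(u)^2\le D^CF_{i+2\ell}$.
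\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda_{i+W}$, $\pi=\pi_\Lambda$, $\Gamma=\Gamma_{i+2\ell}$ and $s^2=F_{i+2\ell}$. By \eqref{mono}, $\pi(u)\le s$ and $[u]^2_\Gamma\le s^2/\gamma$. Put $\tilde u=\chi_{\Lambda_{i+2\ell}}u$.

The superscripts $\pm$ refer to the two states of the switch. We have $V^+(\Lambda)\subset V^-(\Lambda)$, and $Q_\Lambda^+=Q_\Lambda^-+\mathfrak d$ on $V^+(\Lambda)$. In case (F), $\mathfrak d(v)=(q^+-q^-)\int_{\Sigma^z}v^2\vartheta\,d\sigma$, and in case (D), $\mathfrak d=0$. Let $Z=\Lambda_i\cup(\cD\cap\Lambda)$. For functions whose restriction to $Z$ is in $\cW(Z)$, set
$$
S^\pm(v)=Q^\pm_\Lambda(v)+(D+i)\,\pi_Z(v)^2 .
$$
The function $\tilde u$ is of this kind, since the cut-off is constant on each component of $Z$. The cores are inert and the blocks of $\Lambda\setminus Z$ are good, so
\begin{equation}\label{Slow}
S^-(v)\ge S_i(v)+\gamma[v]^2_{\Lambda\setminus Z}.
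\end{equation}
Let $S$ be the one of $S^\pm$ that belongs to $\omega$. Moving the cut-off onto $v$ gives
\begin{equation}\label{cross}
|S(\tilde u,v)|\le D^2s\big(\eta^{1/2}\|v\|_\Lambda+\pi_Z(v)+[v]_\Gamma\big),\qquad |S(\tilde u)|\le D^Cs^2 .
\end{equation}

As $\omega^b$ has no drop, its form $S_{i+W}$ has a negative subspace $X'$ of dimension $n_i$. The restriction of $X'$ to $\Lambda_i$ is a maximal negative subspace of $S_i$. Choose $u'\in X'$ so that $w=\tilde u-u'$ is $S_i$-orthogonal to this subspace. Then
$$
S_i(w)\ge0,\qquad S'(u')\le-\pi(u')^2,
$$
where $S'$ is the one of $S^\pm$ that belongs to $\omega^b$.

Suppose first that $\omega$ is in the state $-$. By \eqref{Slow} and \eqref{cross},
\begin{align*}
\gamma[w]^2_{\Lambda\setminus Z}\le S^-(w)&=S^-(u')+2S^-(\tilde u,w)-S^-(\tilde u)\\
&\le-\pi(u')^2-\mathfrak d(u')+D^Cs\big(s+\pi(u')+[w]_\Gamma\big).
\end{align*}
Hence $[w]^2_{\Lambda\setminus Z}+\mathfrak d(u')\le D^Cs^2$. In case (F) this bounds the trace of $u=u'+w$ on $\Sigma^z$, because $q^+-q^-\ge\gamma$. The Fourier condition then bounds the conormal derivative. In case (D) we have $u=w$ in $z+G$, so both Cauchy data of $u$ are bounded by $C([w]_b+\|h(u)\|_b)\le D^Cs$.

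Now suppose that $\omega$ is in the state $+$. Let $v\in V^-(\Lambda)$ be supported in the interior of the cell $z$. Since $\tilde u+v$ is a test function for the equation of $u'$,
$$
|S^-(\tilde u+v,u')|\le D^2(s+\|v\|_b)\,\pi(u').
$$
By \eqref{Slow}, $S^-(\tilde u+v-u')\ge0$. It follows that
$$
-D^4(s+\|v\|_b)^2\le S^-(\tilde u+v)=S^+(\tilde u)-\mathfrak d(u)+2Q_\Lambda^-(u,v)+Q_\Lambda^-(v),
$$
and hence $\mathfrak d(u)-2Q_\Lambda^-(u,v)\le D^C(s^2+[v]_b^2)$. In case (F), take $v=0$. In case (D), rescaling $v$ gives $|Q_\Lambda^-(u,v)|\le D^Cs[v]_b$. There $u=0$ on $\Sigma^z$, and
$$
Q_\Lambda^-(u,v)=(h(u),v)+\langle a\nabla u\cdot n,v\rangle_{\Sigma^z}.
$$
The trace of $v$ on $\Sigma^z$ is arbitrary, so the claim follows.
\end{proof}

Let $\mathcal F_i$ be the $\sigma$-algebra generated by the coins in $\Lambda_i$. Let $A_i$ be the event that $i$ is active for some $u\in\cW(\Lambda_{i+W})$ with $F_{i+W}>0$. The next lemma finds the coin to be flipped, using only $\mathcal F_i$.

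\begin{lemma}\label{lem-pivot}
$\PP(A_i\,|\,\mathcal F_i)\le\frac14\ell^2\,\PP(\text{drop at }i\,|\,\mathcal F_i)$.
\end{lemma}
\begin{proof}
Fix the coins in $\Lambda_i$. We may assume that $n_i>0$ and that some choice of the other coins has no drop at $i$. For one such choice, fix a negative subspace $X$ of $S_{i+W}$ of dimension $n_i$. By \eqref{mono},
$$
\gamma[v]^2_{\Gamma_i}+\pi_{i+1}(v)^2\le-S_i(v),\qquad v\in X .
$$
Let $(e_k)$ be a basis of $X$, orthonormal for $-S_i$. Define a measure on $\Gamma_i$ by $\mu(b)=\sum_k[e_k]_b^2$. Its total mass is at most $\ell/\gamma$.

Now let $\omega\in A_i$, with a corresponding function $u$. The $S_i$-orthogonal complement of $X|_{\Lambda_i}$ is non-negative. Normalizing the projection of $u$ on $X|_{\Lambda_i}$, we find $v\in X$ with $S_i(v)=-1$ and $|S_i(u,v)|\ge\sqrt{F_i}$. Since $[v]_b^2\le\mu(b)$, inequality \eqref{flux} yields
$$
\sqrt{F_i}\le C\sum_{b\in\Gamma_i}[u]_b\sqrt{\mu(b)}+D^2\pi_{i+1}(u).
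$$
The last term is less than $\frac14\sqrt{F_i}$, because $\pi_{i+1}(u)^2\le F_{i+2\ell}\le e^{-c\gamma\ell}F_i$. Put
$$
P=\{b\in\Gamma_i:\ [u]_b\ge D^{-2d}\sqrt{F_i}\}.
$$
The blocks outside $P$ also contribute less than $\frac14\sqrt{F_i}$. From $[u]_{\Gamma_i}^2\le F_i/\gamma$ and the Cauchy--Schwarz inequality we conclude that $\mu(P)\ge c\gamma$.

We claim that $\omega^b$ has a drop for each $b\in P$. Suppose not. Join the cell of $b$ where $[u]$ is largest to the switch, by a path in $b$ of length at most $L$. Apply the Cauchy data version of \eqref{chain} with $M^2=F_{i-1}/\gamma$, together with Lemma \ref{lem-flip}. This gives
$$
D^{-C}\frac{F_i}{F_{i-1}}\le\Big(D^C\frac{F_{i+2\ell}}{F_{i-1}}\Big)^{\theta^{L+1}} .
$$
Since $i$ is active, we get $\ell\nu_i\le e^{CL}(\nu_i+C\log D)$. This contradicts $\nu_i\ge c\gamma$.

We have shown that
$$
c\gamma\,\mathbf 1_{A_i}(\omega)\le\sum_{b\in\Gamma_i}\mu(b)\,\mathbf 1_{\{\text{drop at }i\}}(\omega^b).
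$$
The measure $\mu$ is fixed, and each map $\omega\mapsto\omega^b$ preserves the conditional law. Taking expectations proves the lemma, because $C\ell/\gamma^2\le\ell^2/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Fix $\eta$ and $T\ge\ell^3D$. The variable
$$
\exp\big(\ell^{-2}\mathbf 1_{A_i}-\mathbf 1_{\{\text{drop at }i\}}\big)
$$
is $\mathcal F_{i+W}$-measurable. By Lemma \ref{lem-pivot}, its conditional expectation given $\mathcal F_i$ is at most $1$. So the product of these variables over the indices $i\in[1,T-W]$ of one residue class modulo $W$ has expectation at most $1$. By \eqref{fuel}, each class has at most $\ell$ drops. If $n_T>0$, Lemma \ref{lem-active} shows that in some class at least $T/(W\ell^3)$ of the events $A_i$ occur. Hence
\begin{equation}\label{fixedeta}
\PP\big(n_T(\eta)>0\big)\le W\exp\Big(\ell-\frac T{W\ell^5}\Big)\le\exp(-T/\ell^7).
\end{equation}

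It remains to handle all $\eta$ at once. Put
$$
T'=\ell^3D,\qquad T=\ell^{13}D,\qquad \eta_*=\exp(-e^{\ell^5D}).
$$
By \eqref{radii}, the radius $\rho_T$ exists. Suppose that $\Lambda_T$ is not $4(D+T)$-inert. Then there is $u$ with $\|u\|_{\Lambda_T}=1$ and $Q_{\Lambda_T}(u)<-4(D+T)\|h\|$; in particular $\|h\|<1$. Choose $\eta=2^{-k}\le1$ in $[\|h\|,2\|h\|]$, or a sufficiently small $\eta=2^{-k}$ if $h=0$. For this $\eta$ we have $F_T>0$, so $n_T(\eta)>0$.

If $\eta<\eta_*$, then \eqref{dexp} and $\rho_{T'}\le C\ell^4D$ give
$$
F_{T'}>(D+T')\,\eta_*\|u\|^2_{\Lambda_{T'}} .
$$
Thus $S_{T'}(u)$ stays negative when $\eta$ is replaced by $\eta_*$, and $n_{T'}(\eta_*)>0$. There are at most $2e^{\ell^5D}$ dyadic numbers in $[\eta_*,1]$. By \eqref{fixedeta}, the probability of failure is at most
$$
2e^{\ell^5D}e^{-\ell^6D}+e^{-D/\ell^4}\le e^{-\sqrt D}.
$$
Finally, $4(D+T)\le\frac14D^{3/2}$, and inertness passes from $\Lambda_T$ to $\Lambda(R)$ by \eqref{union}.
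\end{proof}

\subsection{The multiscale construction}

Let $D_{j+1}=D_j^{3/2}$ and $R_j=D_j^{5/4}$. For each $E\in[0,E_1]$ we define a decreasing sequence of sets $J_j=J_j(E)$ of bad blocks not yet enclosed, and an increasing sequence of unions of cores $\cD_j$. Initially $J_0$ is the set of all bad blocks and $\cD_0=\emptyset$.

An \emph{island} of $J_j$ is a non-empty subset of diameter at most $D_j$, whose distance from the rest of $J_j$ exceeds $D_{j+1}/10$. Its centre is its lexicographically first block. For each island, form the set $\Lambda=\Lambda(R_j)$ about its centre, using the clusters of $\cD_j$. Test whether
$$
E\notin\mathcal U(\Lambda,D_{j+1}/4).
$$
If so, $\Lambda$ is declared a \emph{core of level $j$}, it is added to $\cD_j$, and the island is removed from $J_j$. This defines $\cD_{j+1}$ and $J_{j+1}$.

By Lemma \ref{lem-energy}, a core of level $j$ is $D_{j+1}$-inert. Induction and Lemma \ref{lem-paths} show that it lies within distance $2R_j$ of its centre, and that the clusters of $\cD_j$ have diameter at most $D_j$. Cores are connected, and any two are nested or disjoint. So $\cD_j$ is the disjoint union of its maximal cores, and it contains $J_0\setminus J_j$.

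The \emph{$j$-th state} of a block $x$ records whether $x\in J_j$, and which maximal core of $\cD_j$ contains $x$, if any.

\begin{lemma}\label{lem-msa}
\begin{enumerate}
\item The $j$-th state of $x$ depends only on the data in $B(x,D_j/5)$.
\item As a function of $E$, it is constant between consecutive points of a subset of $[0,E_1]$ which contains both ends and has at most $D_j^{7d}$ elements.
\item For each fixed $E$, $\PP(x\in J_j)\le D_j^{-30d}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $(j+1)$-th state of $x$ is determined by the $j$-th states in $B(x,D_{j+1}/10+5R_j)$ and by the outcome of at most one test, on a set inside this cube. This gives the first claim by induction. By Lemma \ref{lem-energy}, it also shows that the maximal number $M_j$ of breakpoints satisfies $M_{j+1}\le D_{j+1}^{2d}M_j$. As $M_0=2$, we get $M_j\le2D_j^{6d}$.

For the last claim, fix $j_0$ with $\delta:=(2/3)^{j_0}\le1/(200d)$, and put $p=30d/\delta$. We prove that $\PP(x\in J_j)\le D_j^{-p}$. For $j\le j_0$ this follows from $\exp(-L^{3/2})\le D_{j_0}^{-p}$. Let $j\ge j_0$, $j'=j-j_0$ and $k=\lceil p\rceil$. Consider two events.
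\begin{itemize}
\item Both $x$ and some $x'$ with $D_j/2<|x-x'|\le D_{j+1}$ lie in $J_j$. By independence, this has probability at most $(3D_{j+1})^dD_j^{-2p}$.
\item The set $J_{j'}\cap B(x,3R_j)$ has $k$ points at mutual distances greater than $D_{j'}=D_j^\delta$. This has probability at most $(D_j^{2d-p\delta})^k\le D_j^{-2p}$.
\end{itemize}
Suppose that $x\in J_j$ and that neither event occurs. Then $x$ belongs to an island. With $\ell=D_j^{1/100}$, the set $J_{j'}\cap B(x,3R_j)$ has at most $k(3D_{j'})^d\le C\ell^{1/2}$ blocks, and so at most $\ell$ cells. A cluster of $\cD_j$ containing no point of $J_{j'}$ is a cluster of $\cD_{j'}$, and has diameter at most $D_{j'}\le\ell$. Thus the geometric hypotheses of Proposition \ref{prop} hold at the centre of the island, with $D=D_j$.

Condition on all data other than the coins of the blocks, and then reveal, step by step, the coins in the sets tested before step $j$. This determines $J_i$ and $\cD_i$ for $i\le j$, and the unrevealed coins remain independent and fair. A tested set which is not contained in $\cD_j$ has an island that is still in $J_j$, so it lies within distance $D_j$ of $J_j$. Therefore none of the coins needed in Proposition \ref{prop} has been revealed. By that proposition and Lemma \ref{lem-energy}, the test fails with conditional probability at most $e^{-\sqrt{D_j}}$. Altogether,
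$$
\PP(x\in J_{j+1})\le\big((3D_{j+1})^d+1\big)D_j^{-2p}+e^{-\sqrt{D_j}}\le D_{j+1}^{-p}.
$$
\end{proof}

\subsection{Elimination of the energy. Decay of eigenfunctions}

A core may have eigenvalues extremely close to $E$. So a solution that is small around a core might be large inside it. To rule this out we also run the construction at the eigenvalues of the cores.

Let $\mathcal E(y,j)$ be the union of the sets $\sigma(U)\cap[0,E_1]$, where $U$ ranges over the maximal cores of $\cD_j(E)$ containing $y$, for all $E\in[0,E_1]$. By Lemma \ref{lem-msa}, this list has at most $D_j^{9d}$ elements and depends only on the data in $B(y,D_j)$. Let $\omega^{y,j}$ be the medium in which the data in $B(y,D_j)$ are replaced by those of an auxiliary independent copy. It has the law of $\omega$ and is independent of $\mathcal E(y,j)$.

\begin{lemma}\label{lem-as}
Almost surely, the following statements hold for all large $j$.
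\begin{enumerate}
\item For every $E\in[0,E_1]$, the set $J_j(E)\cap B(0,D_j^3)$ has diameter at most $D_j$.
\item For every $y\in B(0,D_j^3)$ and $t\in\mathcal E(y,j)$, the construction in the medium $\omega^{y,j}$ satisfies $J_i(t)\cap B(y,D_i^4)=\emptyset$ for all $i\ge j$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|x-x'|>D_j$, the sets $\{E:x\in J_j(E)\}$ and $\{E:x'\in J_j(E)\}$ are independent. If they intersect, there is a breakpoint $t$ of one of them such that the other contains $t$, or contains $t+1/n$ for all large $n$. By Lemma \ref{lem-msa} and Fatou's lemma, this has probability at most $4D_j^{7d-30d}$. There are at most $CD_j^{6d}$ pairs $x,x'$. The second statement fails with probability at most $CD_j^{3d+9d}\sum_{i\ge j}D_i^{4d-30d}$. Both bounds are summable in $j$, and the Borel--Cantelli lemma applies.
\end{proof}

A \emph{generalized eigenfunction} is a non-zero solution in the whole medium such that
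$$
\alpha(u)^2:=\sum_b(1+|b|)^{-2d}[u]_b^2<\infty .
$$
By Lemma \ref{lem-three}, it vanishes identically on no block.

\begin{lemma}\label{lem-decay}
Assume statement 2 of Lemma \ref{lem-as} at level $j$. Let $u$ be a generalized eigenfunction with energy $E\in[0,E_1-\gamma]$. Let $|y|\le D_j^3$ and $D_{j+1}/3\le\Delta\le D_j^3$. If $J_j(E)\cap B(y,\Delta)=\emptyset$, then
$$
\|u\|_y^2\le D_j^C\,e^{-c\gamma\Delta}\,\alpha(u)^2 .
$$
\end{lemma}
\begin{proof}
Normalize $\alpha(u)=1$. If $y\in\cD_j(E)$, let $U$ be the maximal core and $U'$ the cluster containing $y$. Put
$$
m=Q_{U'}(u),\qquad\tau=3m/\|u\|_U^2 .
$$
The cluster $U'$ consists of cores and of at least one good block. So $m\ge Q_U(u)$ and $m>0$. We call the case $y\in\cD_j(E)$, $\tau\le\gamma$ \emph{resonant}. In this case Lemma \ref{lem-energy} provides $t\in\mathcal E(y,j)$ with $|t-E|\le\tau$.

Consider two families of sets. The first consists of the cores of level less than $j$ at the energy $E$. The second is empty unless we are in the resonant case, where it consists of all cores at the energy $t$ in the medium $\omega^{y,j}$. Let $\cS$ be the union of all these sets and their outer layers. For $r\ge1$, let $U_r$ be the set of blocks joined to $y$ by a path with at most $r$ blocks outside $\cS$. Then
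$$
B(y,r-1)\subset U_r,\qquad\Gamma U_r\subset U_{r+1}\setminus\cS ,
$$
and each core of either family lies inside or outside $U_r$.

By assumption, for $i\ge j$ only cores of level less than $i$ meet $B(y,D_i^4/2)$. Lemma \ref{lem-paths} therefore gives
\begin{equation}\label{balls}
U_r\subset B(y,2r+D_i)\qquad\text{if }i\ge j,\ r\le D_i^4/10 .
\end{equation}
Put $r_0=\lfloor\Delta/4\rfloor$. For $r\ge r_0$, the least admissible $i$ in \eqref{balls} satisfies $D_i\le r$. So $U_r\subset B(y,3r)$, and the cores of the second family in $U_r$ are $r$-inert at the energy $t$.

Set $\Phi_r=Q_{U_r}(u)$, computed at the energy $E$. By \eqref{flux},
\begin{equation}\label{Phi}
|\Phi_r|\le C[u]^2_{\Gamma U_r},\qquad\text{and hence}\qquad|\Phi_r|\le r^C\quad\text{for }r\ge r_0 .
\end{equation}
For $r<r_0$, the set $U_{r+1}\setminus U_r$ is a disjoint union of cores of the first family and good blocks. Thus \eqref{union} and \eqref{Phi} give $\Phi_{r+1}\ge(1+c\gamma)\Phi_r$. For the same reason, $\Phi_1\ge m$ if $y\in\cD_j(E)$, and $\Phi_1\ge\gamma[u]_y^2$ otherwise. Consequently
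\begin{equation}\label{growth}
\Phi_{r_0}\ge e^{c\gamma\Delta}\,\Phi_1 .
\end{equation}
Outside the resonant case we have $\|u\|_y^2\le3\Phi_1/\gamma$, and the claim follows from \eqref{Phi} and \eqref{growth}.

In the resonant case, let $r\ge r_0$. The set $U_{r+1}\setminus U_r$ avoids $B(y,D_j)$, so the media $\omega$ and $\omega^{y,j}$ agree on it. It is a disjoint union of cores of the second family and good blocks. Apply \eqref{union} at the energy $t$, where $h=(E-t)u$, and return to the energy $E$. We obtain
$$
\Phi_{r+1}\ge\Phi_r+\gamma[u]^2_{\Gamma U_r}-(r+2)\,\tau\|u\|^2_{U_{r+1}}\ge(1+c\gamma)\Phi_r-\tau r^C .
$$
Since $\Phi_r$ grows at most polynomially, iteration gives
$$
\Phi_{r_0}\le\tau\sum_{k\ge0}(1+c\gamma)^{-k}(r_0+k)^C\le\tau D_j^C .
$$
With \eqref{growth} this yields $e^{c\gamma\Delta}m\le3D_j^C\,m/\|u\|_U^2$. The number $m>0$ cancels, however small it is, and the lemma follows.
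\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-main}]
Fix a realization for which Lemma \ref{lem-as} holds. For large $|y|$, choose $j$ with $D_{j+1}\le|y|<D_{j+2}$. For every $E\in[0,E_1]$, at least one of the cubes $B(0,|y|/3)$ and $B(y,|y|/3)$ is disjoint from $J_j(E)$. Apply Lemma \ref{lem-decay} at the centre of this cube, and the bound $\|u\|_b\le(1+|b|)^d\alpha(u)$ at the other centre. We get
\begin{equation}\label{sudec}
\|u\|_0\,\|u\|_y\le C_\omega\,e^{-c\gamma|y|}\,\alpha(u)^2
\end{equation}
for all $y$ and all generalized eigenfunctions with energy in $I=[0,E_1-\gamma]$.

As $\|u\|_0\ne0$, each such $u$ decays exponentially. By Caccioppoli's inequality it has finite energy, so it is an eigenfunction of $H$. There are only countably many eigenvalues, and Lemma \ref{lem-gef} shows that the spectrum in $I$ is pure point.

Let $(u_k)$ be an orthonormal eigenbasis of the range of $\mathbf 1_I(H)$. Lemma \ref{lem-gef} gives $\sum_k\alpha(u_k)^2<\infty$. If $\psi$ is supported in the block $0$, then \eqref{sudec} implies
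$$
\sup_t\big\|e^{-itH}\mathbf 1_I(H)\psi\big\|_y\le\|\psi\|_0\sum_k\|u_k\|_0\|u_k\|_y\le C'_\omega\,e^{-c\gamma|y|}\|\psi\|_0 .
$$
By stationarity, almost surely such a bound holds for every block in place of $0$. This completes the proof.
\end{proof}

\section{Auxiliary results}

\begin{lemma}[Propagation of smallness]\label{lem-three}
There are $E_0>0$, $\theta\in(0,1)$ and $C$ with the following property. Let $0\le E\le E_0$ and let $z_0,\dots,z_k$ be a path of cells. Let $U$ consist of the cells $z_0,\dots,z_{k-1}$ and their neighbours, and let $u\in\cW(U)$. Suppose that $\|h\|_U\le M$, and that $[u]_z\le M$ for every cell $z$ of $U$. Then
\begin{equation}\label{chain}
\frac{[u]_{z_0}}M\le C\Big(\frac{[u]_{z_k}+\|h\|_U}M\Big)^{\theta^k}.
\end{equation}
If $z_k$ and its neighbours are also included in $U$, then \eqref{chain} holds with $\mathfrak c_{z_k}(u)$ in place of $[u]_{z_k}$ and $\theta^{k+1}$ in place of $\theta^k$.
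\end{lemma}
\begin{proof}
We use the following consequence of the three-ball inequality \cite[Theorems 1.7 and 5.1]{ARRV}. Let ${\rm div}(A\nabla u)+Vu=f$ in a bounded connected Lipschitz open set $\mathcal O$, where $A$ is symmetric, Lipschitz and uniformly elliptic and $V$ is bounded. For $\mathcal O'\Subset\mathcal O$ there are $C$ and $\theta\in(0,1)$ such that
\begin{equation}\label{arrv}
\|u\|_{L^2(\mathcal O')}\le C\big(s+\|f\|_{L^2(\mathcal O)}\big)^\theta\big(\|u\|_{L^2(\mathcal O)}+s+\|f\|_{L^2(\mathcal O)}\big)^{1-\theta}.
\end{equation}
Here $s$ is either the $L^2$ norm of $u$ on a fixed ball in $\mathcal O$, or the $H^{1/2}\times H^{-1/2}$ norm of its Cauchy data on a fixed smooth component of $\partial\mathcal O$. The constants depend only on the geometry and on the bounds for $A$ and $V$.

Let $\mathcal O'\Subset\mathcal O''$ be thin neighbourhoods of the boundary of a cell $z$, free of holes. They are connected and meet every adjacent cell. Take a cut-off $\chi$ equal to $1$ on the cell and supported in its union with $\mathcal O'$. Test the equation with $\chi^2u$. For small $E_0$, the Friedrichs inequality gives
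$$
[u]_z\le C\big(\|u\|_{L^2(\mathcal O')}+\|h\|_U\big).
$$
Now apply \eqref{arrv} in $\mathcal O=\mathcal O''$, with a ball lying in the next cell of the path. The numbers $x_i=([u]_{z_i}+\|h\|_U)/M$ then satisfy $x_i\le Cx_{i+1}^\theta$. Iteration gives \eqref{chain}.

For the last assertion, let $\mathcal O$ be the union of $z_k+Y$ and $\mathcal O''$. Near $\Sigma^{z_k}$ the function $u$ satisfies a Fourier condition, a Dirichlet condition or an interior equation. In each case $H^2$ regularity gives $\|u\|_{H^{3/2}(\Sigma^{z_k})}\le CM$. By interpolation, the norm of the Cauchy data is at most $C\mathfrak c_{z_k}(u)^{2/3}M^{1/3}$. One more application of \eqref{arrv}, with a smaller $\theta$, finishes the proof.
\end{proof}

\begin{lemma}[Crossing sparse sets]\label{lem-paths}
For each $i\ge0$, let $\mathcal X_i$ be a union of two sets of blocks, in each of which the mutual distances exceed $D_{i+1}/10$. Put
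$$
\cS_j=\bigcup_{i<j}\ \bigcup_{x\in\mathcal X_i}B(x,3R_i).
$$
Every path whose ends are at distance $\Delta$ has at least $(\Delta-D_j)/2$ blocks outside $\cS_j$. In particular, the components of $\cS_j$ have diameter at most $D_j$.
\end{lemma}
\begin{proof}
Let $s_j=\lfloor D_j/100\rfloor$. Let $c_j$ be the largest number such that every path with ends at distance at least $s_j$ has at least $c_j(s_j+1)$ blocks outside $\cS_j$. Then $c_0=1$. Split a path with ends at distance $\Delta$ into crossings of disjoint annuli about its starting point. This shows that it has at least $c_j(\Delta-s_j)$ blocks outside $\cS_j$.

Now follow a path from $y$ until it first reaches distance $s_{j+1}$. The cube $B(y,s_{j+1})$ meets at most two of the cubes $B(x,3R_j)$, $x\in\mathcal X_j$. Discard the distances from $y$ that occur in these two cubes. What remains is at most three annuli, of total width at least $s_{j+1}-CR_j$, and the path crosses each of them. Hence
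$$
c_{j+1}\ge(1-CD_j^{-1/4})\,c_j .
$$
As $D_0$ is large, $c_j\ge1/2$ for all $j$.
\end{proof}

\begin{lemma}[Eigenfunction expansion]\label{lem-gef}
For every orthonormal system $(u_k)$ in the range of $\mathbf 1_{[0,E_0]}(H)$ we have $\sum_k\alpha(u_k)^2<\infty$. For every spectral measure of $H$, almost every $E\in[0,E_0]$ has a generalized eigenfunction.
\end{lemma}
\begin{proof}
This is standard, and we recall the argument. The form of $H$ is a Dirichlet form. By extension into the holes it satisfies Nash's inequality. So $e^{-H}$ maps $L^2$ to $L^\infty$ \cite[Section 2.4]{Da}, and $\sum_k\|u_k\|_b^2$ is bounded uniformly in $b$. Since $H$ is bounded on the spectral subspace, the same holds for $\sum_k\|Hu_k\|_b^2$. By Caccioppoli's inequality it holds for $\sum_k[u_k]_b^2$. Thus the embedding $\iota$ of this subspace into the Hilbert space with norm $\alpha$ is a Hilbert--Schmidt operator.

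On a cyclic subspace, identified with $L^2(\mu)$, the embedding therefore has the form $\iota f=\int f(E)u_E\,d\mu(E)$, with $\int\alpha(u_E)^2\,d\mu<\infty$. It is injective, so $u_E\neq0$ for $\mu$-almost every $E$. Testing with a countable dense set of compactly supported functions of the form domain shows that $u_E$ is a solution at the energy $E$, for $\mu$-almost every $E$.
\end{proof}

\end{document}
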